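\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{notation}{Notation}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\cc}{\mathfrak c}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\bU}{\mathbf U}
\newcommand{\bom}{\boldsymbol\omega}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\sech}{sech}
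\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Global dispersive water waves in finite depth]{Construction of global dispersive solutions of the two-dimensional gravity water wave equations in finite depth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the final state problem for two-dimensional gravity water waves over a flat bottom, for a dense class of final states of arbitrary size. Every linear wave whose spectrum is smooth and compactly supported away from zero is, after a logarithmic correction of its phase, the large time profile of a solution. To our knowledge, these are the first nonzero solutions of this system that are shown to exist for all large times and to decay. We solve the equations from infinity around an accurate profile, using changes of unknown that remove the loss of derivatives and the resonance with long waves.
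\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the equations of two-dimensional gravity water waves over a flat bottom:
\begin{equation}\label{ww}
\begin{cases}
\eta_t=G(\eta)\psi,\\[2pt]
\psi_t+\eta+\dfrac12\psi_x^2-\dfrac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)}=0.
\end{cases}
\end{equation}
The fluid occupies the region $x\in\R$, $-1<y<\eta(t,x)$. The function $\psi$ is the trace of the velocity potential on the surface, and $G(\eta)$ is the Dirichlet--Neumann operator. Gravity and depth are normalized to $1$, and there is no surface tension.

In \cite{La05}, Lannes proved that \eqref{ww} is locally well posed in Sobolev spaces; see \cite{La13} for the history of this question. In infinite depth, the large time behaviour of small localized solutions is known. Wu \cite{Wu09} proved almost global existence. Later, Ionescu--Pusateri \cite{IoPu15} and Alazard--Delort \cite{AlDe15} proved global existence and modified scattering, and Ifrim--Tataru \cite{IfTa16} gave another proof. For a three-dimensional fluid over a flat bottom, global solutions were obtained by Wang \cite{Wa19}.

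Much less is known for \eqref{ww}. In \cite{HaIfTa17}, Harrop-Griffiths--Ifrim--Tataru proved that data of size $\varepsilon$ give solutions up to times of order $\varepsilon^{-2}$. In \cite{DuScWa16}, D\"ull--Schneider--Wayne justified the nonlinear Schr\"odinger approximation on the same time scale. For recent large time results over a variable bottom, see \cite{FrMe26}. The system has arbitrarily small solitary waves \cite{FrHy54}, so small solutions need not decay. The lack of a global theory was pointed out by Pego--Sun \cite{PeSu16} as an obstacle to proving the nonlinear stability of these waves. With strong surface tension, Ming--Rousset--Tzvetkov \cite{MiRoTz15} constructed solutions that converge to a sum of solitary waves. As far as we know, it has remained open whether \eqref{ww} has even one nonzero solution of finite energy that exists for all large times and disperses.

We answer this question by prescribing the behaviour at $t=+\infty$. For the cubic Schr\"odinger equation, this \emph{final state problem} was solved for small data by Ozawa \cite{Oz91}. Hayashi--Ozawa \cite{HaOz94} treated the derivative Schr\"odinger equation by a gauge transformation, and Lindblad--Soffer \cite{LiSo05} treated the Klein--Gordon equation. For recent results on Schr\"odinger equations with large final states, see Kawamoto--Mizutani \cite{KaMi26} and Shen--Wu \cite{ShWu26}. These works do not apply to \eqref{ww}, which is quasilinear and has resonant quadratic terms.

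\subsection{Wave trains}

We use the unknown $U=(\eta,u)$, where $u=\psi_x$. Let $\Psi$ be the harmonic function in $H^1$ of the fluid domain that vanishes on the bottom and satisfies $\Psi_y-\eta_x\Psi_x=u$ on the surface. Let $K(\eta)u$ be its trace on the surface. The operator $K(\eta)$ is symmetric, and $G(\eta)\psi=-\partial_xK(\eta)u$. Set
\[
B=\frac{\eta_xu-\partial_xK(\eta)u}{1+\eta_x^2},\qquad V=u-B\eta_x .
\]
Then \eqref{ww} takes the form
\begin{equation}\label{sys}
\cP(U):=U_t+\partial_xF(U)=0,\qquad F(U)=\Big(K(\eta)u,\ \eta+\tfrac12u^2-\tfrac12(1+\eta_x^2)B^2\Big).
\end{equation}
Conversely, $\psi$ is recovered from a solution of \eqref{sys} by integrating the second equation of \eqref{ww} in time.

With $D=-i\partial_x$, we have $K(0)=\cc(D)^2$, where
\[
\cc(\xi)=\sqrt{\frac{\tanh\xi}{\xi}},\qquad \omega(\xi)=\xi\,\cc(\xi).
\]
For a pair $U=(\eta,u)$ and a sign $\tau$, we write $U^\tau=\frac12(\eta+\tau\cc(D)u)$. The linearization of \eqref{sys} at zero is $(\partial_t+i\tau\omega(D))U^\tau=0$. The function $\omega$ is smooth and odd, and for $\xi>0$
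\[
4\omega^3\omega''=-(\tanh\xi-\xi\sech^2\xi)^2-4\xi^2\tanh^2\xi\,\sech^2\xi<0 .
\]
Hence $\omega'$ decreases from $1$ to $0$ on $[0,\infty)$, and exactly one wave travels along each ray $x=vt$ with $0<|v|<1$. Its direction $\sigma$, wave number $k>0$, phase velocity $c$ and phase $\theta$ are given by
\[
\sigma=\sgn v,\qquad \omega'(k)=|v|,\qquad c=\sigma\cc(k),\qquad \theta=t\Theta(v),\quad \Theta=k(v-c).
\]
With $\kappa=\tanh k$, we set
\begin{equation}\label{beta}
\beta(v)=\frac{k(9-10\kappa^2+9\kappa^4)}{4c^3\kappa^2}-\frac{2k}{c}\left(1+\frac{(2v-c/2)^2}{1-v^2}\right).
\end{equation}
This is Whitham's coefficient of nonlinear dispersion \cite{Wh67}. Given an amplitude $A(v)$, the profile of a wave train is
\begin{equation}\label{profile}
R(t,x)=2\Re\big(a_0e^{i\theta}\big)\Big(1,\frac1c\Big),\qquad a_0=t^{-1/2}A(v)\,e^{-i\beta(v)|A(v)|^2\log t},\qquad v=\frac xt .
\end{equation}

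\begin{theorem}\label{main1}
Let $A\in C_c^\infty((-1,0)\cup(0,1);\mathbb C)$. There exist $T_0>0$ and a solution $U=(\eta,u)\in C^\infty([T_0,\infty);H^\infty(\R)^2)$ of \eqref{sys}, with $|\eta|\le\frac12$, such that for every integer $s\ge0$
\begin{equation}\label{est1}
\norm{U(t)-R(t)}_{H^s}\le C_st^{-1/2},\qquad \norm{U(t)-R(t)}_{W^{s,\infty}}\le C_st^{-1},\qquad\forall t\ge T_0 .
\end{equation}
In particular $\norm{U(t)}_{W^{s,\infty}}=O(t^{-1/2})$.
\end{theorem}

\begin{remark}
There is no condition on the size of $A$; the time $T_0$ and the constants depend on $A$. The rates in \eqref{est1} are those of the second harmonic and of the mean flow forced by $R$. These terms are computed in Section \ref{s-app}.
\end{remark}

\subsection{Modified scattering}

We can also prescribe the final state on the Fourier side. We use the unitary Fourier transform. The conserved energy of \eqref{sys} is $\mathcal H(U)=\frac12\int(\eta^2+uK(\eta)u)\,dx$.

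\begin{theorem}\label{main2}
Let $W^+,W^-$ be real functions with $\widehat{W^\pm}\in C_c^\infty(\R\setminus\{0\})$, and set
\[
\Lambda_\sigma(\xi)=\sgn(\xi)\,\beta(\sigma\omega'(\xi))\,\frac{|\widehat{W^\sigma}(\xi)|^2}{|\omega''(\xi)|},\qquad\sigma=\pm .
\]
There exists a smooth solution $U$ of \eqref{sys} on an interval $[T_0,\infty)$ such that, for all $s\ge0$ and $\sigma=\pm$,
\begin{equation}\label{est2}
\norm[\big]{U^\sigma(t)-e^{-i\sigma t\omega(D)-i\Lambda_\sigma(D)\log t}\,W^\sigma}_{H^s}\le C_st^{-1/2},\qquad\forall t\ge T_0 .
\end{equation}
Its energy is $\norm{W^+}_{L^2}^2+\norm{W^-}_{L^2}^2$. If $W^\sigma\neq0$, then $e^{i\sigma t\omega(D)}U^\sigma(t)$ has no limit in $L^2$.
\end{theorem}

\begin{remark}
These final states are dense in the energy space of the linear system. We do not treat final states whose spectrum reaches $\xi=0$, where the Korteweg--de Vries regime begins, and we do not claim uniqueness in the class \eqref{est2}. Global existence for arbitrary small localized initial data is a different question, which we do not settle.
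\end{remark}

Our strategy comes from Phan's construction \cite{Ph21} of multi-solitons for derivative Schr\"odinger equations, which builds on Le Coz--Li--Tsai \cite{CoLiTs15}. There, a gauge transformation removes the term that obstructs the estimates. The new system is solved from $t=+\infty$ around a profile whose defect decays faster than the growth allowed by Gr\"onwall's inequality. The profile itself need not be small.

For \eqref{sys}, the loss of derivatives in the linearized system is removed by the good unknown used in \cite{La05}. This is not enough. Since $R$ has size $t^{-1/2}$, the energy method allows a growth $e^{C\sqrt t}$, and the normal form that should improve it is singular at frequency zero. Our main step is a second change of unknown, which subtracts from the long waves a slowly varying multiple of the linearized momentum density. It reduces the growth to a fixed power of $t$. We then build a profile whose defect decays faster than every power, and we conclude by the Nash--Moser theorem.

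Several ingredients are borrowed. A weight near frequency zero similar to ours appears in \cite{DuScWa16}, following earlier work of Schneider. Correcting the energy instead of the unknown is the method of \cite{HuIfTaWo15,HaIfTa17}. Approximate solutions of high order are used to overcome a Gr\"onwall factor in \cite{Gr00,LiSo05,MiRoTz15}, and the Nash--Moser theorem is applied to \eqref{ww} in \cite{La05}.

Sections \ref{s2} and \ref{s3} contain the proofs of Theorems \ref{main1} and \ref{main2}. The tools are proved in Section \ref{s4}: the structure of $K(\eta)$ (Lemma \ref{lemK}), the approximate solution (Lemma \ref{lemapp}), the energy estimate (Lemma \ref{lemE}) and the solvability of the linearized system (Lemma \ref{lemlin}).

Two known results will be needed. In the second one we use the terminology of \cite{Ha82}.

\begin{lemma}[Shape derivative, {\cite[Theorem 3.21]{La13}}]
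For $\eta,u,\zeta\in H^\infty(\R)$ with $\inf\eta>-1$, we have $dG(\eta)[\zeta]\psi=-G(\eta)(B\zeta)-\partial_x(V\zeta)$. Equivalently,
\begin{equation}\label{shape}
dK(\eta)[\zeta]\,u=V\zeta-K(\eta)\partial_x(B\zeta).
\end{equation}
\end{lemma}

\begin{lemma}[Nash--Moser, {\cite[Theorems II.3.1.1 and III.1.1.1]{Ha82}}]\label{NM}
Let $\cE$ be a tame Fr\'echet space with norms $\norm{\cdot}_n$, let $\mathcal U\subset\cE$ be open, and let $\mathcal F:\mathcal U\to\cE$ be a smooth tame map. Assume that $d\mathcal F(h)$ is bijective for all $h\in\mathcal U$, that $(h,f)\mapsto d\mathcal F(h)^{-1}f$ is continuous, and that for some $d$ and all $n$
\[
\norm{d\mathcal F(h)^{-1}f}_n\le C_n\big(\norm{f}_{n+d}+\norm{h}_{n+d}\norm{f}_d\big).
\]
Then $\mathcal F(\mathcal U)$ is open.
\end{lemma}

\begin{notation}\leavevmode
\begin{enumerate}
\item $\partial^\alpha$ is a derivative in $(t,x)$, and $v=x/t$.
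\item $X^s=H^s\times H^{s-1/2}$, $X=X^0$, and $\langle f,g\rangle=\Re\int f\cdot\bar g\,dx$.
\item $C^n_b$ is the space of functions with $n$ bounded continuous derivatives.
\item $F_n$ is the term of degree $n$ in the Taylor series of $F$ at zero, and $K_n(\eta)$ is that of $K(\eta)$.
\item Constants in $\lesssim$ and $O(\cdot)$ may depend on $A$ and on the indices of the norms, but not on $t$.
\end{enumerate}
\end{notation}

\section{Proof of Theorem \ref{main1}}\label{s2}

The argument has three steps.

\medskip\noindent\textbf{Step 1. The profile and the linearized system}

For a large time $T_1$, fixed in Lemma \ref{lemE}, let $\cE$ be the space of smooth maps $h:[T_1,\infty)\times\R\to\R^2$ such that, for all $n$,
\[
\norm{h}_n=\sum_{j+|\alpha|\le n}\ \sup_{t\ge T_1}t^{4j}\norm{\partial^\alpha h(t)}_{L^2}<\infty .
\]
Lemma \ref{lemapp} provides a function $U^a$ with $\cP(U^a)\in\cE$ and
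\begin{equation}\label{UaR}
\norm{\partial^\alpha(U^a-R)}_{L^2}\lesssim t^{-1/2},\qquad\norm{\partial^\alpha(U^a-R)}_{L^\infty}\lesssim t^{-1}\qquad\text{for all }\alpha .
\end{equation}
We look for a solution $U=U^a+h$ with $h\in\cE$, and we set $\mathcal F(h)=\cP(U^a+h)$.

To an increment $\dot U=(\dot\eta,\dot u)$ we associate the good unknown
\begin{equation}\label{good}
Z=(\zeta,w)=\big(\dot\eta,\ \dot u-\partial_x(B\dot\eta)\big).
\end{equation}
Write $K=K(\eta)$. By \eqref{shape},
\begin{equation}\label{dF}
dF(U)\dot U=\Big(V\zeta+Kw,\ \ (1+VB_x)\zeta+Vw+B\,\partial_x(V\zeta+Kw)\Big).
\end{equation}
Hence the equation $d\mathcal F(h)\dot U=(f_1,f_2)$ is equivalent to
\begin{equation}\label{lin}
\cL Z:=Z_t+\partial_x(MZ)=\big(f_1,\ f_2-\partial_x(Bf_1)\big),
\end{equation}
where
\[
M=\begin{pmatrix}V&K\\ \fa&V\end{pmatrix},\qquad \fa=1+B_t+VB_x .
\]

\medskip\noindent\textbf{Step 2. The hypotheses of the Nash--Moser theorem}

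The space $\cE$ is tame. Indeed, extend $h$ across $t=T_1$ by Seeley's operator, cut it into pieces where $t^4\sim2^i$, and cut each piece into space-time frequencies of size $2^l$. The piece $(i,l)$ is $O(2^{-n\max(i,l)}\norm h_n)$ in $L^\infty_tL^2_x$, and $h$ is recovered by summing with slightly larger cut-offs. Thus $\cE$ is a tame direct summand of a space of exponentially decreasing sequences. Moreover, Landau's inequality on unit time intervals gives the interpolation inequality
\begin{equation}\label{interp}
\norm h_n^2\lesssim\norm h_{n-1}\norm h_{n+1}.
\end{equation}

Let $\mathcal U=\{h\in\cE:\norm h_d<1\}$ with $d$ large. By the chain rule, a derivative $\partial^\alpha$ of $d^mF(U)[h_1,\dots,h_m]$ is a sum of terms
\[
d^{m+l}F(U)[\partial^{\alpha_1}h_1,\dots,\partial^{\alpha_m}h_m,\partial^{\gamma_1}U,\dots,\partial^{\gamma_l}U],
\]
where the multi-indices add up to $\alpha$. By Remark \ref{remK}(2), such a term is bounded in $L^2$ by the product of the $H^5$ norms of its arguments. All derivatives of $U^a$ are bounded in $L^2$. We put the weight $t^{4j}$ on $h_1$ and use \eqref{interp}. This gives tame estimates for $d^m\mathcal F$ for every $m\ge1$. Since $\mathcal F(0)\in\cE$, Taylor's formula shows that $\mathcal F:\mathcal U\to\cE$ is a smooth tame map.

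By Lemma \ref{lemlin}, the operator $\cL$ is invertible on $\cE$, with tame estimates. The substitutions in \eqref{good} and in the right side of \eqref{lin} are triangular, and they are tame together with their inverses. So $d\mathcal F(h)^{-1}$ exists and satisfies the estimate of Lemma \ref{NM}, after we increase $d$. Its continuity follows from
\[
d\mathcal F(h)^{-1}-d\mathcal F(h')^{-1}=d\mathcal F(h)^{-1}\big(d\mathcal F(h')-d\mathcal F(h)\big)d\mathcal F(h')^{-1}.
\]

\medskip\noindent\textbf{Step 3. Existence of the wave train}

By Lemma \ref{NM}, the set $\mathcal F(\mathcal U)$ is a neighbourhood of $\cP(U^a)$ in $\cE$. Let $\chi_0$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Then $\chi_0(t/T)\cP(U^a)$ tends to $\cP(U^a)$ in $\cE$ as $T\to\infty$. For large $T$ there is therefore $h\in\mathcal U$ with
\[
\cP(U^a+h)=\chi_0(t/T)\,\cP(U^a).
\]
The function $U=U^a+h$ solves \eqref{sys} for $t\ge 2T$. The estimates \eqref{est1} follow from \eqref{UaR} and $h\in\cE$. Taking $T_0\ge2T$ large, we also have $|\eta|\le\frac12$. \qed

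\section{Proof of Theorem \ref{main2}}\label{s3}

We apply Theorem \ref{main1} with
\[
A(v)=e^{i\sigma\pi/4}\,|\omega''(k)|^{-1/2}\,\widehat{W^\sigma}(k),\qquad\sigma=\sgn v,\quad k=k(v).
\]
Then $\beta|A|^2=\Lambda_\sigma(k)$. The function compared with $U^\sigma$ in \eqref{est2} is twice the real part of
\[
\frac1{\sqrt{2\pi}}\int_0^\infty e^{it(v\xi-\sigma\omega(\xi))}\,e^{-i\Lambda_\sigma(\xi)\log t}\,\widehat{W^\sigma}(\xi)\,d\xi .
\]
Each derivative of the amplitude in $\xi$ costs a factor $\log t$. We use stationary phase, and integration by parts when there is no stationary point. The integral equals $1_{\sigma v>0}\,a_0e^{i\theta}$, up to a term whose $x$-derivatives of all orders are $O(t^{-5/4}(1+|v|)^{-1})$. This term is $O(t^{-3/4})$ in $H^s$. By Lemma \ref{lemwkb}, we also have $R^\sigma=2\Re(1_{\sigma v>0}\,a_0e^{i\theta})+O(t^{-3/4})$ in $H^s$. Hence \eqref{est2} follows from \eqref{est1}.

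By Lemma \ref{lemK}, $K(\eta(t))$ tends to $\cc(D)^2$ in operator norm on $L^2$. Conservation of energy gives
\[
\mathcal H(U)=\lim_{t\to\infty}\big(\norm{U^+}_{L^2}^2+\norm{U^-}_{L^2}^2\big)=\norm{W^+}_{L^2}^2+\norm{W^-}_{L^2}^2 .
\]
Finally, suppose that $e^{i\sigma t\omega(D)}U^\sigma(t)$ converges in $L^2$. Comparing the times $t$ and $e^st$ in \eqref{est2}, we get $(e^{-is\Lambda_\sigma}-1)\widehat{W^\sigma}=0$ for all $s$. Thus $\Lambda_\sigma\widehat{W^\sigma}=0$. The function $\beta$ is odd and real analytic on $0<|v|<1$, and $|\beta|\sim2k^{5/2}$ as $v\to0$. Its zeros are therefore isolated, and $W^\sigma=0$. \qed

\section{Some auxiliary lemmas}\label{s4}

\subsection{Properties of the operator $K(\eta)$}

We call \emph{convolution operator} of degree $n$ a finite sum of maps
\begin{equation}\label{conv}
(f_1,\dots,f_n)\mapsto\int_{\R^n}\prod_{j=1}^n(\partial_x^{l_j}f_j)(x-y_j)\,d\mathfrak m(y),
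\end{equation}
where $\mathfrak m$ is a complex measure with absolute moments of all orders. Its symbol $q(\xi_1,\dots,\xi_n)$ is defined by its action on exponentials. This class is stable under products and compositions. It contains the Fourier multipliers with symbols in the H\"ormander classes $S^s$, as one sees by factoring out a power of $1-\partial_x^2$.

Let $\mathcal K$ be the Banach algebra of operators with a $C^2$ kernel $\mathsf k(x,x')$ such that
\[
\sum_{i+j\le2}\int_\R e^{|y|}\sup_x\big|(\partial_x^i\partial_{x'}^j\mathsf k)(x,x-y)\big|\,dy<\infty .
\]
By Schur's test, these operators map $H^{-1}$ to $H^1$ and $L^\infty$ to $W^{1,\infty}$. We write $\cT=i\tanh D=\partial_xK_0$.

\begin{lemma}\label{lemK}
There is $\delta>0$ such that $S(\eta)=K(\eta)-K_0$ extends to a bounded holomorphic map from the ball $\norm\eta_{C^4_b}<2\delta$ to $\mathcal K$. The terms $K_n(\eta)u$ are convolution operators in $(\eta,\dots,\eta,u)$. As compositions of operators,
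\begin{equation}\label{K12}
K_1(\eta)=\eta+\cT\eta\cT,\qquad K_2(\eta)=\tfrac12\partial_x\eta^2\cT+\tfrac12\cT\eta^2\partial_x+\cT\eta\,\partial_x\cT\eta\cT .
\end{equation}
\end{lemma}

\begin{proof}
Put $s=x-x'$. The Dirichlet Green function of the strip $|y|<1$ is
\[
\Gamma=\frac1{4\pi}\log\frac{\cosh\frac\pi2s+\cos\frac\pi2(y+y')}{\cosh\frac\pi2s-\cos\frac\pi2(y-y')} .
\]
On $y=y'=0$ we have $\partial_{y'}\Gamma=0$ for $s\ne0$, and $2\Gamma$ equals the kernel $\mathsf k_0(s)=\frac1\pi\log\coth\frac{\pi|s|}4$ of $K_0$. Green's formula for $\Psi$ at a point of the surface gives
\[
(1+\mathsf D)K(\eta)u=(K_0+\mathsf E)u .
\]
Here $\mathsf D$ and $\mathsf E$ have the kernels $2(\partial_{y'}-\eta'(x')\partial_{x'})\Gamma$ and $2\Gamma-\mathsf k_0$, taken at $y=\eta(x)$, $y'=\eta(x')$.

The function $\Gamma+\frac1{4\pi}\log(s^2+(y-y')^2)$ is analytic for small $y,y'$. Let $\chi\in C_c^\infty(\R)$ equal $1$ on $[-1,1]$, and set
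\[
\delta_1=\int_0^1\eta'(x-rs)\,dr,\qquad\delta_2=\int_0^1r\,\eta''(x-rs)\,dr .
\]
The kernels of $\mathsf D$ and $\mathsf E$ are then
\[
\frac{\chi(s)\,\delta_2}{\pi(1+\delta_1^2)}+\mathsf d\big(s,\eta(x),\eta(x'),\eta'(x')\big),\qquad-\frac{\chi(s)}{2\pi}\log(1+\delta_1^2)+\mathsf e\big(s,\eta(x),\eta(x')\big).
\]
The functions $\mathsf d,\mathsf e$ are smooth in $s$ and holomorphic in the other variables near zero, and they vanish when those variables do. They are $O(e^{-\pi|s|/2})$ with all derivatives. So $\mathsf D$ and $\mathsf E$ are holomorphic in $\eta\in C^4_b$ near zero, with values in $\mathcal K$. They vanish at $\eta=0$, and their Taylor coefficients are convolution operators. Since $e^{|s|}\mathsf k_0\in L^1$, we have $\mathcal KK_0\subset\mathcal K$. The first two claims follow by expanding
\[
S=(1+\mathsf D)^{-1}(\mathsf E-\mathsf DK_0).
\]
To get \eqref{K12}, take $\zeta=\eta$ in \eqref{shape} and identify the homogeneous terms. The terms of degree one and two in $B$ are $-\cT u$ and $-\eta u_x-\partial_x\cT(\eta\cT u)$.
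\end{proof}

\begin{remark}\label{remK}
The maps $S$ and $F$ commute with translations, so derivatives in $x$, like derivatives in $t$, are computed by the chain rule. Also, $B$, $V$ and the second component of $F$ are smooth pointwise functions of $\eta,\eta_x,u,\partial_xKu$. For $\norm\eta_{C^4_b}\le\delta$, we obtain the following facts.
\begin{enumerate}
\item We have $\partial^\alpha(Sw)=\sum\binom\alpha\gamma S^{(\gamma)}\partial^{\alpha-\gamma}w$, where $S^{(\gamma)}\in\mathcal K$ is a sum of terms $d^mS(\eta)[\partial^{\gamma_1}\eta,\dots,\partial^{\gamma_m}\eta]$ with $\sum\gamma_j=\gamma$.
\item The map $F$ is smooth from $H^5$ to $L^2$, and its differentials are bounded on bounded sets.
\item The Taylor coefficients of $F,B,V$ are convolution operators. Suppose that all derivatives of $U$ are $O(1)$ in $L^2$ and $O(t^{-1/2})$ in $L^\infty$. Then the Taylor remainders after degree $n$ are $O(t^{-n/2})$ in $L^2$ and $O(t^{-(n+1)/2})$ in $L^\infty$, with all derivatives.
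\item The second components of $F_2$ and $F_3$ are $\frac12u^2-\frac12(\cT u)^2$ and $-(\cT u)\big(\eta u_x+\partial_x\cT(\eta\cT u)\big)$.
\end{enumerate}
\end{remark}

\subsection{Construction of the approximate solution}\label{s-app}

Let $\Sigma=\supp A$. We modify $\Theta$ away from $\Sigma$ so that $\Theta\in C_c^\infty(\R)$. Then $|\partial^\alpha\theta|\lesssim t^{1-|\alpha|}$, and for $v$ near $\Sigma$
\begin{equation}\label{eik}
\theta_x=k,\qquad\theta_t=-\sigma\omega(k),\qquad\sigma\omega'(k)=v,\qquad\sigma\omega''(k)\,\theta_{xx}=\frac1t .
\end{equation}
Let $\cA^\nu$ be the set of smooth functions $b(t,x)$, $t\ge1$, such that
\[
\norm{\partial^\alpha b(t)}_{L^2}\le C_{\alpha,\varepsilon}\,t^{\nu+\frac12-|\alpha|+\varepsilon}\qquad\text{for all $\alpha$ and all $\varepsilon>0$.}
\]
By Sobolev's inequality $|\partial^\alpha b|\lesssim t^{\nu-|\alpha|+\varepsilon}$, so $\cA^\nu\cA^{\nu'}\subset\cA^{\nu+\nu'}$. We say that $b$ \emph{lives on} $\Sigma$ if $(1-\chi(v))b\in\bigcap_\nu\cA^\nu$ for every cut-off $\chi$ equal to $1$ near $\Sigma$. When such a function is used to define a correction, we first multiply it by a cut-off supported where \eqref{eik} holds.

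Let $\cW^\nu$ be the set of finite sums $\sum_mb_me^{im\theta}$, where $b_m\in\cA^\nu$, $b_{-m}=\overline{b_m}$, and $b_m$ lives on $\Sigma$ for $m\ne0$. The coefficients are part of the data, and they are transformed according to the next lemma.

\begin{lemma}\label{lemwkb}
Let $Q$ be a convolution operator with symbol $q$, and let $b_j\in\cA^{\nu_j}$, $m_j\in\mathbb Z$. Set $\nu=\sum\nu_j$ and $m=\sum m_j$. Then $Q(b_1e^{im_1\theta},\dots,b_ne^{im_n\theta})=be^{im\theta}$, where
\[
b-q(m_1\theta_x,\dots,m_n\theta_x)\,b_1\cdots b_n\in\cA^{\nu-1}.
\]
If one of the $b_j$ lives on $\Sigma$, so does $b$. If $n=1$, then
\[
b-q(m\theta_x)b_1+iq'(m\theta_x)\partial_xb_1+\tfrac i2m\theta_{xx}\,q''(m\theta_x)b_1\in\cA^{\nu-2}.
\]
\end{lemma}

\begin{proof}
The statements are preserved under composition with $\partial_x$, so we take $l_j=0$ in \eqref{conv}. Then
\[
b(t,x)=\int\prod_jb_j(t,x-y_j)\,e^{im_j(\theta(t,x-y_j)-\theta(t,x))}\,d\mathfrak m(y).
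\]
We insert the expansions
\[
b_j(x-y)=b_j-y\,\partial_xb_j+\cdots,\qquad\theta(x-y)-\theta(x)=-y\theta_x+\tfrac12y^2\theta_{xx}+\cdots,
\]
and keep the factors $e^{-im_jy_j\theta_x}$. Each further order gains $t^{-1}$ and costs a power of $|y|$. The same holds for each derivative in $(t,x)$. Integration in $y$ gives the two formulas. The region $|y|\ge\varepsilon t$ contributes less than any power of $t$, which gives the claim about $\Sigma$.
\end{proof}

For a pair $f\in\cW^\nu$ we distinguish three parts. The \emph{mean} is the coefficient with $m=0$. The \emph{resonant part} is the coefficient of $e^{i\theta}$ in $f^\tau$ on the region $\sgn v=\tau$. Apart from this coefficient and its conjugate, the coefficients of $e^{im\theta}$ in $f^\pm$ with $m\neq0$ are called \emph{nonresonant}. The mean of an element of $\partial_x\cW^\nu$ belongs to $\cA^{\nu-1}$.

By the \emph{defect} of $U\in\cW^{-1/2}$ we mean $U_t+\partial_x(F_1+\dots+F_n)(U)$ with $n$ large. Since $F_n(U)\in\cW^{-n/2}$, each statement below is independent of $n$ once $n$ is large enough.

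We will use the identities $\kappa=kc^2$, $\tanh2k=2\kappa/(1+\kappa^2)$ and $1-\kappa^2=c(2v-c)$. Let $\beta_0$ be the first term in \eqref{beta}, and set
\[
L=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad\mathbf g=\frac1c\,(2,\,2v-c),\quad\mathbf l=k\Big(v-\frac c2,\,1\Big),\quad\mathbf h=\frac{\big(c(3-\kappa^2),\ 3+\kappa^4\big)}{4c^3\kappa^2}.
\]
For $a\in\cA^{-1/2}$ living on $\Sigma$ and a real pair $r\in\cA^{-1}$, define
\[
\bU[a,r]=\sum_{\sigma=\pm}\big(1,\sigma\cc(D)^{-1}\big)\,2\Re\big(1_{\sigma v>0}\,ae^{i\theta}\big)+4\Re\big(a^2e^{2i\theta}\big)\mathbf h+r .
\]

\begin{lemma}\label{lemstokes}
Let $\mathcal D=\partial_t+v\partial_x+\frac1{2t}$. The defect of $\bU[a,r]$ has
\begin{itemize}
\item mean in $r_t+\partial_x(Lr+|a|^2\mathbf g)+\cA^{-3}$;
\item resonant part in $\mathcal Da+i(\beta_0|a|^2+\mathbf l\cdot r)a+\cA^{-5/2}$;
\item nonresonant coefficients in $\cA^{-3/2}$ for odd $m$, and in $\cA^{-2}$ for even $m$.
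\end{itemize}
If $(a,r)$ is changed by an element of $\cA^\nu\times\cA^{\nu-1/2}$ with $\nu\le-\frac12$, then a remainder listed in $\cA^{\nu'}$ is changed by an element of $\cA^{\nu'+\nu+1/2}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemwkb} and \eqref{eik}, the linear terms give $\mathcal Da+\cA^{-5/2}$ in the resonant part and $r_t+L\partial_xr+\cA^{-3}$ in the mean. In the nonlinear terms, even harmonics have the orders $-1,-2,\dots$ and odd harmonics have the orders $-\frac32,-\frac52,\dots$. So only the principal terms of orders $-1$ and $-\frac32$ are needed. By Lemma \ref{lemwkb}, they are computed with frozen coefficients. After a shift of $\theta$, we may take $a=\epsilon/2$ real and
\[
U=\epsilon\,(1,1/c)\cos\theta+\epsilon^2\mathbf h\cos2\theta+r .
\]
From \eqref{K12} and Remark \ref{remK}(4),
\[
F_2\big((1,1/c)\cos\theta\big)=\frac14\mathbf g+\left(\frac{1-\kappa^2}{2c(1+\kappa^2)},\ \frac{1+\kappa^2}{4c^2}\right)\cos2\theta .
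\]
The first term gives the mean. The coefficient of $\cos2\theta$ equals $c\mathbf h-\big(\frac{c^2}{1+\kappa^2}\mathbf h_2,\mathbf h_1\big)$, and $\cc(2k)^2=c^2/(1+\kappa^2)$. Hence the second harmonic of the defect cancels at order $-1$.

At order $-\frac32$, the coefficient of $\cos\theta$ in $(1,c)\cdot(F_2+F_3)(U)$ is
\[
\epsilon\big((2v-c)r_1+2r_2\big)+\epsilon^3\left(\frac{1+\kappa^2}{2c}\mathbf h_1+\frac{1-\kappa^2}{1+\kappa^2}\mathbf h_2+\frac{\kappa^2(3\kappa^2-1)}{2c^3(1+\kappa^2)}\right),
\]
where the last term comes from $F_3$. The large bracket equals
\[
\frac{9-\kappa^2-\kappa^4+9\kappa^6}{8c^3\kappa^2(1+\kappa^2)}=\frac{\beta_0}{2k}.
\]
The contribution to the resonant part is $ik/4$ times this coefficient of $\cos\theta$, which is the stated formula.

Each remainder is a sum of multilinear expressions in $a,\bar a,r$, and its order was obtained by adding the orders of the arguments. This proves the last claim.
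\end{proof}

Set $r_0=|a_0|^2(v-L)^{-1}\mathbf g$. This is $t^{-1}$ times a function of $v$, so $\partial_tr_0=-\partial_x(vr_0)$. Also $\beta=\beta_0+\mathbf l\cdot(v-L)^{-1}\mathbf g$. Therefore
\begin{equation}\label{a0r0}
\partial_tr_0+\partial_x(Lr_0+|a_0|^2\mathbf g)=0,\qquad\mathcal Da_0+i(\beta_0|a_0|^2+\mathbf l\cdot r_0)a_0=0 .
\end{equation}

\begin{lemma}\label{lemapp}
There is a smooth function $U^a$, defined for large $t$, with the following properties.
\begin{enumerate}
\item All derivatives of $\cP(U^a)$ decay in $L^2$ faster than any power of $t$.
\item For every $N$, the difference $U^a-\bU[a_0,r_0]$ is the sum of an element of $\cW^{-3/2}$ and of a function whose derivatives are all $O(t^{-N})$ in $L^2$.
\end{enumerate}
In particular \eqref{UaR} holds.
\end{lemma}

\begin{proof}
We use three elementary inversions.

(a) If $f\in\cA^{\nu-1}$ and $\nu<-\frac12$, then $r_t+L\partial_xr=f$ has a solution in $\cA^\nu$. Indeed, $L$ has the eigenvalues $\pm1$, and $-\int_0^\infty f(t+s,x\pm s)\,ds$ inverts $\partial_t\pm\partial_x$.

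(b) If $f\in\cA^{\nu-1}$ lives on $\Sigma$ and $\nu<0$, integration from infinity along the rays solves $(\partial_t+v\partial_x)b=f$, with $b\in\cA^\nu$ living on $\Sigma$.

(c) On a nonresonant coefficient in $\cA^\nu$, the operator $\partial_t+i\tau\omega(D)$ acts as multiplication by $i(\tau\omega(mk)-m\sigma\omega(k))$, up to $\cA^{\nu-1}$. This factor does not vanish near $\Sigma$, because $0<\omega(mk)<m\omega(k)$ for $m\ge2$. So we can divide by it.

For $\nu\le-\frac32$, we say that $U$ has \emph{level} $\nu$ if $U-\bU[a_0,r_0]\in\cW^{-3/2}$ and the defect of $U$ has
\[
\text{nonresonant part in }\cA^{\nu-1/2},\qquad\text{resonant part in }\cA^{\nu-1},\qquad\text{mean in }\cA^{\nu-3/2}.
\]
By Lemma \ref{lemstokes} and \eqref{a0r0}, $\bU[a_0,r_0]$ fails to have level $-\frac32$ only because of its odd nonresonant coefficients. We cancel them by (c), adding an element of $\cW^{-3/2}$ with odd harmonics. The new nonlinear terms lie in $\partial_x\cW^{-2}$ with even harmonics, or in $\partial_x\cW^{-5/2}$. This gives a function of level $-\frac32$.

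Suppose that $U$ has level $\nu$. By (a) and (c), we add an element of $\cW^{\nu-1/2}$ that cancels the mean and the nonresonant part at leading order. The new nonlinear terms lie in $\partial_x\cW^{\nu-1}$. The defect now has nonresonant part in $\cA^{\nu-1}$, mean in $\cA^{\nu-2}$, and a resonant part $g\in\cA^{\nu-1}$.

Next we add $\bU[a_0+\dot a,r_0+\dot r]-\bU[a_0,r_0]$, where $\dot a\in\cA^\nu$ and $\dot r\in\cA^{\nu-1/2}$ solve
\begin{equation}\label{incr}
\begin{cases}
\dot r_t+\partial_x(L\dot r+2I\mathbf g)=0,\\
\mathcal D\dot a+i\beta|a_0|^2\dot a+i(2\beta_0I+\mathbf l\cdot\dot r)a_0=-g,
\end{cases}
\qquad I=\Re(\overline{a_0}\,\dot a).
\end{equation}
Its interaction with the earlier corrections lies in $\partial_x\cW^{\nu-3/2}$. In the two principal expressions of Lemma \ref{lemstokes}, the terms nonlinear in $(\dot a,\dot r)$ lie in $\cA^{2\nu-1}$ and $\cA^{2\nu-1/2}$ respectively. By that lemma, the new function has level $\nu-\frac12$.

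To solve \eqref{incr}, we first treat $I$ as an independent unknown. By (b), we define $I\in\cA^{\nu-1/2}$ through
\begin{equation}\label{eqI}
(\partial_t+v\partial_x)(tI)=-t\Re(\overline{a_0}\,g).
\end{equation}
We obtain $\dot r$ from (a). We then obtain $\dot a$ from (b), applied to $t^{1/2}e^{i\beta|A|^2\log t}\dot a$. Since $2\beta_0I+\mathbf l\cdot\dot r$ is real, $\Re(\overline{a_0}\,\dot a)$ also solves \eqref{eqI}. So $t(I-\Re(\overline{a_0}\,\dot a))$ is constant along the rays. It tends to zero, so it vanishes, and \eqref{incr} holds.

We have built $U_\nu$ of level $\nu$ for $\nu=-\frac32,-2,\dots$, with $U_{\nu-1/2}-U_\nu\in\cW^\nu$. As in Borel's lemma, set
\[
U^a=U_{-3/2}+\sum_\nu\big(1-\chi_0(t/t_\nu)\big)(U_{\nu-1/2}-U_\nu),
\]
with $\chi_0$ as in Section \ref{s2}. If the times $t_\nu$ increase fast enough, all derivatives of $U^a-U_\nu$ are $O(t^{\nu+1})$ in $L^2$, for every $\nu$. This gives (2). The functions $a_0^2e^{2i\theta}$ and $r_0$ are $O(t^{-1})$ with all derivatives and are supported in $|x|\le t$, so \eqref{UaR} follows. By Remark \ref{remK}(3), all derivatives of $\cP(U_\nu)$ are $O(t^{\nu+1})$ in $L^2$. By Remark \ref{remK}(2), the same holds for $\cP(U^a)-\cP(U_\nu)$. Since $\nu$ is arbitrary, (1) follows.
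\end{proof}

\subsection{Energy estimate for the linearized system}

From now on $U=U^a+h$ with $\norm h_{d_0}\le1$, where $d_0$ is a large fixed integer. In this subsection we only use that $\norm{\partial^\alpha h(t)}_{L^2}\le t^{-4}$ for $|\alpha|<d_0$, so the constants are independent of $h$ and $T_1$. For a coefficient, $O(t^{-s})$ denotes a bound in $L^\infty$ for it and for the finitely many derivatives that occur below; this fixes $d_0$. For an operator, it denotes a bound for the norm on $L^2$.

Fix an even function $\chi_1\in C_c^\infty(\R\setminus\{0\})$ equal to $1$ near $k(\Sigma)$, and a compact neighbourhood $\Omega\subset\R\setminus\{0\}$ of its support. Set
\[
\eta_\sigma=\chi_1(D)\,2\Re\big(1_{\sigma v>0}\,a_0e^{i\theta}\big)=O(t^{-1/2}),\qquad\sigma=\pm .
\]
We often write $\cc,\omega$ for $\cc(D),\omega(D)$.

\begin{lemma}\label{lemcoef}
Let $\mu\in C_c^\infty(\R)$.
\begin{enumerate}
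\item Up to terms $O(t^{-1})$, we have $\partial_t\eta_\sigma=-i\sigma\omega\eta_\sigma$ and
\[
\eta=\sum_\sigma\eta_\sigma,\qquad V=\sum_\sigma\sigma\cc^{-1}\eta_\sigma,\qquad\fa=1-\sum_\sigma\omega^2\eta_\sigma .
\]
With the same error, multiplication by $\mu(x/t)$ acts on $\eta_\sigma$ and $\cc^{-1}\eta_\sigma$ as the multiplier $\mu(\sigma\omega'(D))$.
\item The pair $\Xi=\mu(x/t)\,(V,\eta)$ satisfies $\Xi_t+M^T\Xi_x=O(t^{-3/2})$.
\item There is a function $p=1+O(t^{-1/2})$ with $p_t+Vp_x-pV_x=O(t^{-5/4})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from \eqref{UaR}, Lemma \ref{lemwkb} and Remark \ref{remK}(3), since the linear parts of $V$ and $B$ are $u$ and $-\cT u$.

For (2), let $(e_1,e_2)=\cP(U)=O(t^{-4})$. We apply \eqref{dF} to $\dot U=U_x$, for which $Z=(\eta_x,V_x)$. This gives
\[
V_t+VV_x+\fa\eta_x=e_2-B\partial_xe_1,\qquad\eta_t+KV_x+V\eta_x=e_1 .
\]
The left sides are the components of $(\partial_t+M^T\partial_x)(V,\eta)$. The derivatives of $\mu(x/t)$, and its commutator with $K$, gain a factor $t^{-1}$. Since $(V,\eta)=O(t^{-1/2})$, part (2) follows.

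For (3), take $\mu=1/c$ near $\Sigma$ and $p=1-\mu(x/t)V$. Then
\[
p_t+Vp_x-pV_x=-(\mu\partial_t+\partial_x)V+O(t^{-3/2}).
\]
By Lemma \ref{lemapp} and Remark \ref{remK}(3), $V\in\cW^{-1/2}+O(t^{-2})$. By \eqref{eik}, $(\mu\partial_t+\partial_x)\theta=0$ near $\Sigma$. Hence $\mu\partial_t+\partial_x$ maps $\cW^{-1/2}$ to $\cW^{-3/2}$.
\end{proof}

Let $m(\xi_0,\xi_1)$ be smooth for $\xi_0\in\Omega$, and a symbol of order $s$ in $\xi_1$, together with its derivatives in $\xi_0$. We write $m(\eta_\sigma,\cdot)$ for the corresponding bilinear multiplier. It is the pseudodifferential operator with symbol $m(D_x,\xi_1)\eta_\sigma(x)$, whose seminorms in $S^s_{1,0}$ are $\lesssim\norm{\eta_\sigma}_{L^\infty}\lesssim t^{-1/2}$. Let $\cB^s$ be the set of finite sums of such operators. With $\xi=\xi_0+\xi_1$ and three signs $\tau,\sigma,\rho$, set
\[
\Delta=\tau\omega(\xi)-\sigma\omega(\xi_0)-\rho\omega(\xi_1).
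\]

\begin{lemma}\label{lemphase}
For $\xi_0\in\Omega$, the function $\Delta$ vanishes only if $\xi_1=0$ and $\tau=\sigma$, or if $\xi=0$ and $\rho=\sigma$. These zeros are simple in $\xi_1$. For large $|\xi_1|$, the function $1/\Delta$ is a symbol of order $0$ if $\tau=\rho$, and of order $-\frac12$ if $\tau\neq\rho$.
\end{lemma}

\begin{proof}
If no frequency vanishes, their absolute values are $s_1,s_2,s_1+s_2$ in some order. Then $\Delta\ne0$, because
\[
\max(\omega(s_1),\omega(s_2))<\omega(s_1+s_2)<\omega(s_1)+\omega(s_2).
\]
At $\xi_1=0$ we have $\Delta=(\tau-\sigma)\omega(\xi_0)$, and at $\xi=0$ we have $\Delta=(\rho-\sigma)\omega(\xi_0)$. In both cases $|\partial_{\xi_1}\Delta|\ge1-\omega'(\xi_0)>0$. Finally, $\omega(\xi)-\omega(\xi_1)$ has order $-\frac12$, while $\omega(\xi)+\omega(\xi_1)$ is elliptic of order $\frac12$.
\end{proof}

The next lemma is the main estimate. We set $\norm f_*=\norm f_X+t^{1/2}\norm f_{H^{-1}}$.

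\begin{lemma}\label{lemE}
There are $T_1,\lambda,C>0$, independent of $h$, and quadratic forms $E_t$ on $X$, such that for $t\ge T_1$
\[
C^{-1}\norm Z_X^2\le E_t(Z)\le Ct\norm Z_X^2 .
\]
Moreover, if $Z$ is smooth in $t$ with values in $H^\infty$ and $\cL Z=f$, then
\begin{equation}\label{dE}
\Big|\frac d{dt}E_t(Z)\Big|\le\frac{2\lambda}tE_t(Z)+C\,E_t(Z)^{1/2}\norm f_* .
\end{equation}
\end{lemma}

\begin{proof}
We take $T_1$ so large that $\norm\eta_{C^4_b}\le\delta$ and $\fa,p\in[\frac12,2]$. In this proof, a term such as $O(t^{-1}\norm Z_X)$ is a function with this bound in $L^2$. Let $M_0$ be the value of $M$ at $U=0$.

\medskip\noindent\textbf{Step 1. A change of unknown for the long waves}

Fix a sign $\tau$. Let $\Xi=\mu(x/t)(V,\eta)$, with $\mu$ to be chosen, and let $\mathsf k$ be the kernel of $K$. Put
\[
H(x,y)=\partial_x\Xi_1(x)\,\mathsf k(x,x-y)\,w(x-y),\qquad J(x)=\int_\R\int_0^1y\,H(x+sy,y)\,ds\,dy .
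\]
Since $\mathsf k$ is symmetric,
\[
\Xi_x\cdot MZ-(M^T\Xi_x)\cdot Z=\int\big(H(x,y)-H(x+y,y)\big)\,dy=-\partial_xJ .
\]
This gives the local conservation law
\[
\partial_t(\Xi\cdot Z)+\partial_x(\Xi\cdot MZ+J)=(\Xi_t+M^T\Xi_x)\cdot Z+\Xi\cdot f .
\]
We also have, for each sign $\rho$,
\begin{equation}\label{Zrho}
(\partial_t+i\rho\omega)Z^\rho=-\partial_x\big((M-M_0)Z\big)^\rho+f^\rho .
\end{equation}
Combining the two equations and using $i\omega=\partial_x\cc$, we find
\begin{equation}\label{low}
(\partial_t+i\tau\omega)(Z^\tau-\Xi\cdot Z)=\partial_x\mathcal MZ-(\Xi_t+M^T\Xi_x)\cdot Z+f^\tau-\Xi\cdot f,
\end{equation}
where
\begin{equation}\label{calM}
\mathcal MZ=-\big((M-M_0)Z\big)^\tau+\Xi\cdot MZ+J-\tau\cc\,(\Xi\cdot Z).
\end{equation}

The map $w\mapsto J$ is an average of translations and of multiplications by $C^1_b$ functions. Thus all four terms in \eqref{calM} are bounded on $H^{-1}$. By Lemmas \ref{lemK} and \ref{lemcoef}(1), we make an error $O(t^{-1})$ in this norm if we keep only their parts linear in $\eta_\pm$.

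Let $\chi\in C_c^\infty(\R)$ be even, equal to $1$ near zero, and supported in an interval disjoint from $\Omega$. Since $Z=\sum_\rho(1,\rho\cc^{-1})Z^\rho$, there are smooth symbols $m_{\sigma\rho}$ such that
\[
\chi(D)\mathcal MZ=\chi(D)\sum_{\sigma,\rho}m_{\sigma\rho}(\eta_\sigma,Z^\rho)+O(t^{-1}\norm Z_X).
\]

We compute $m_{\sigma\sigma}(\xi_0,-\xi_0)$. Write $c=\sigma\cc(\xi_0)$ and $v=\sigma\omega'(\xi_0)$, and insert $\eta_\sigma=e^{i\xi_0x}$ and $Z=(1,1/c)e^{-i\xi_0x}$. By \eqref{K12} and Lemma \ref{lemcoef}(1), the linear part of $(M-M_0)Z$ is
\[
\big(2/c,\ c^{-2}-\omega(\xi_0)^2\big)=\mathbf g(v).
\]
The linear part of $\Xi$ is $\mu(v)(1/c,1)e^{i\xi_0x}$, so $\Xi\cdot Z=2\mu/c$ and $\Xi\cdot M_0Z=2\mu$. For $K=K_0$, the symbol of $J$ as a bilinear function of $(\Xi_1,w)$ is $\xi_0\big(\cc(\xi_0)^2-\cc(\xi_1)^2\big)/\xi$. At $\xi=0$ this gives $J=2\mu\,\xi_0\cc'(\xi_0)/\cc(\xi_0)=2\mu(v/c-1)$. Altogether,
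\[
m_{\sigma\sigma}(\xi_0,-\xi_0)=-\frac12(\mathbf g_1+\tau\mathbf g_2)+\frac{2\mu(v)}c\,(v-\tau).
\]
Since $|v|<1$, we can choose $\mu\in C_c^\infty(\R)$ with
\[
\mu(v)=\frac{c\,(\mathbf g_1+\tau\mathbf g_2)}{4(v-\tau)}\qquad\text{for }|v|\in\omega'(\Omega).
\]
Then $m_{\sigma\sigma}$ vanishes on $\xi=0$. Moreover $\xi_1\neq0$ when $\xi\in\supp\chi$. By Lemma \ref{lemphase}, all the symbols $n_{\sigma\rho}=\chi(\xi)m_{\sigma\rho}/(i\Delta)$ are smooth, with compact support in $\xi_1$.

Let $\mathcal NZ=\sum n_{\sigma\rho}(\eta_\sigma,Z^\rho)$, which is $O(t^{-1/2}\norm Z_{H^{-1}})$. By \eqref{Zrho} and the equation for $\eta_\sigma$,
\begin{equation}\label{eqN}
(\partial_t+i\tau\omega)\mathcal NZ=\chi(D)\mathcal MZ+O\big(t^{-1}\norm Z_X+\norm f_{H^{-1}}\big).
\end{equation}
We now define the new unknown
\begin{equation}\label{phi}
\phi_\tau=(t^{-1/2}+\partial_x)^{-1}\Big(\chi(D)(Z^\tau-\Xi\cdot Z)-\partial_x\mathcal NZ\Big).
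\end{equation}
Set $\phi=(\phi_+,\phi_-)$ and $N=\norm Z_X+\norm\phi_{L^2}$. The spectrum of $\phi$ lies in $\supp\chi$, and $N\lesssim t^{1/2}\norm Z_X$.

Apply $\partial_t+i\tau\omega$ to the large bracket in \eqref{phi}. By \eqref{low}, \eqref{eqN} and Lemma \ref{lemcoef}(2), the result has the form
\[
\partial_x\,O(t^{-1}\norm Z_X)+O\big(t^{-3/2}\norm Z_X+\norm f_{H^{-1}}\big).
\]
The operator $(t^{-1/2}+\partial_x)^{-1}$ has norm at most $t^{1/2}$, and its product with $\partial_x$ has norm at most $1$. Its time derivative contributes $O(t^{-1}\norm\phi_{L^2})$. Hence
\begin{equation}\label{eqphi}
(\partial_t+i\tau\omega)\phi_\tau=O\big(t^{-1}N+\norm f_*\big).
\end{equation}
The definition \eqref{phi} also shows that
\begin{equation}\label{chiZ}
\chi(D)Z^\tau=\partial_x\phi_\tau+O(t^{-1/2}N).
\end{equation}

\medskip\noindent\textbf{Step 2. Symmetrization}

Let $\fb=\sqrt\fa$ and $z=(z_+,z_-)$, where $z_\tau=\frac12(\fb\zeta+\tau\cc w)$. The norms $\norm z_{L^2}$ and $\norm Z_X$ are equivalent. The system $\cL Z=f$ reads
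\begin{align*}
(\partial_t+V\partial_x)(\fb\zeta)+i\fb\omega(\cc w)&=(\fb_t+V\fb_x-\fb V_x)\zeta-\fb\,\partial_xSw+\fb f_1,\\
(\partial_t+V\partial_x)(\cc w)+i\fb\omega(\fb\zeta)&=-i[\omega,V]w-i[\omega,\fb](\fb\zeta)+\cc f_2 .
\end{align*}
The commutators have order $-\frac12$, and $w=\cc^{-1}(z_+-z_-)$. Up to $O(t^{-1})$ in $\mathcal K$, we have $S=\sum K_1(\eta_\sigma)$. The symbol $1-\tanh\xi\tanh\xi_1$ of $K_1$ decays rapidly in $\xi_1$ for $\xi_0\in\Omega$.

Set $\bom=\operatorname{diag}(\omega,-\omega)$ and $P=V\partial_x+i(\fb-1)\bom$. By Lemma \ref{lemcoef}(1), we obtain
\begin{equation}\label{eqz}
(\partial_t+i\bom+P)z=\mathcal Rz+O(\norm f_X),\qquad\mathcal R\in\cB^0+O(t^{-1}).
\end{equation}
Also $P+P^*=-V_x+i[\fb,\bom]\in\cB^0+O(t^{-1})$. So there is a matrix $\mathcal R_1$ with entries in $\cB^0$ such that
\begin{equation}\label{dz}
\Big|\frac12\frac d{dt}\norm z_{L^2}^2-\langle\mathcal R_1z,z\rangle\Big|\lesssim t^{-1}N^2+N\norm f_* .
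\end{equation}

\medskip\noindent\textbf{Step 3. Correction of the energy}

Let $\fd=\partial_x(1+\partial_x)^{-1}$ and
\[
Y=(1+\partial_x)\phi+(1+\partial_x)\partial_x^{-1}(1-\chi(D))z .
\]
The multiplier acting on $z$ has order zero, so $\norm Y_{L^2}\lesssim N$. Since $z_\tau-Z^\tau=\frac12(\fb-1)\zeta$, the relation \eqref{chiZ} gives $z=\fd Y+O(t^{-1/2}N)$. Therefore
\begin{equation}\label{RY}
\big|\langle\mathcal R_1z,z\rangle-\langle\fd^*\mathcal R_1\fd\,Y,Y\rangle\big|\lesssim t^{-1}N^2 .
\end{equation}
The commutator of $P$ with a scalar multiplier of order zero is $O(t^{-1/2})$, and so is $P$ itself on bounded frequencies. Thus \eqref{eqphi} and \eqref{eqz} give
\begin{equation}\label{eqY}
(\partial_t+i\bom+P)Y=O\big(t^{-1/2}N+\norm f_*\big).
\end{equation}

The entry $(\tau,\rho)$ of $\fd^*\mathcal R_1\fd$ is a sum of operators $m(\eta_\sigma,\cdot)$ of order zero whose symbols contain the factor $\xi\xi_1$. Define $\cC$ by dividing each of these symbols by $i\Delta$. By Lemma \ref{lemphase}, the diagonal entries of $\cC$ are in $\cB^0$ and the others are in $\cB^{-1/2}$. By construction,
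\[
\partial_t\cC+[i\bom,\cC]=\fd^*\mathcal R_1\fd+O(t^{-1}).
\]

Next, $[P,\cC]=O(t^{-1})$. Indeed, both factors have size $t^{-1/2}$, so we only need to check that the order is at most zero. This is true for $[V\partial_x,\cC]$, since $V\partial_x$ is scalar. In $[(\fb-1)\bom,\cC]$, the diagonal entries are scalar commutators. The other entries are sums of products of operators of orders $\frac12$ and $-\frac12$.

Using \eqref{eqY} and $P+P^*=O(t^{-1/2})$, we conclude that
\begin{equation}\label{dC}
\Big|\frac d{dt}\langle\cC Y,Y\rangle-\langle\fd^*\mathcal R_1\fd\,Y,Y\rangle\Big|\lesssim t^{-1}N^2+N\norm f_* .
\end{equation}
Finally, set
\[
E_t(Z)=\tfrac12\norm z_{L^2}^2+\tfrac12\norm\phi_{L^2}^2-\langle\cC Y,Y\rangle .
\]
Since $\cC=O(t^{-1/2})$, this form is equivalent to $N^2$ if $T_1$ is large. The estimate \eqref{dE} follows from \eqref{eqphi}, \eqref{dz}, \eqref{RY} and \eqref{dC}.
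\end{proof}

\subsection{Existence of solutions of the linearized system}

\begin{lemma}\label{lemlin}
There is an integer $d$ with the following property. If $h,f\in\cE$ and $\norm h_d<1$, then $\cL Z=f$ has a unique solution $Z\in\cE$, and for all $n$
\[
\norm Z_n\lesssim\mathfrak M_{n+1},\qquad\text{where }\ \mathfrak M_n=\norm f_{n+d}+\norm h_{n+d}\norm f_d .
\]
\end{lemma}

\begin{proof}
Take $d\ge d_0+2$ with $4d\ge\lambda+3$. For $\gamma\neq0$, let $M^{(\gamma)}$ be obtained from $M$ by replacing $V,\fa,K$ by $\partial^\gamma V,\partial^\gamma\fa,S^{(\gamma)}$, and let $M^{(0)}=M$. By Remark \ref{remK}, the chain rule and \eqref{interp},
\begin{equation}\label{tamecoef}
\norm{\partial_x(M^{(\gamma)}Z)}_X\lesssim\big(1+\norm h_{|\gamma|+d_0}\big)\norm Z_{X^1},\qquad\big(1+\norm h_{i+d}\big)\mathfrak M_{n-i}\lesssim\mathfrak M_n .
\end{equation}
We first estimate a given solution $Z\in\cE$.

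\medskip\noindent\textbf{Step 1. Derivatives in space}

Let $p$ be as in Lemma \ref{lemcoef}(3), and set $Z_l=p^l\partial_x^lZ$. The factor $p^l$ keeps the exponent of growth independent of $l$. By Leibniz's rule,
\[
\cL Z_l=p^l\partial_x^lf+l\,\frac{p_t+Vp_x-pV_x}p\,Z_l+g_l,
\]
where $g_0=0$ and, for $l\ge1$,
\[
\norm{g_l}_X\lesssim\norm Z_{X^{l-1/2}}+\sum_{i=2}^l\big(1+\norm h_{i+d_0}\big)\norm Z_{X^{l-i+1}} .
\]
The sum bounds the terms in which $\partial_x^l$ puts $i\ge2$ derivatives on $M$. The remaining terms are, up to constants and powers of $p$,
\[
V_{xx}\partial_x^{l-1}Z,\qquad\big(\partial_x[\partial_x,S]\partial_x^{l-1}w,\ \partial_x(\fa_x\partial_x^{l-1}\zeta)\big),\qquad\big([\partial_xK,p^l]\partial_x^lw,\ p_x\fa\,\partial_x^l\zeta\big).
\]
They are bounded in $X$ by $\norm Z_{X^{l-1/2}}$, because $\partial_xK=\cT+\partial_xS$ and both $[\cT,p^l]$ and $\partial_xS$ map $H^{-1}$ to $L^2$.

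We apply Lemma \ref{lemE} to $Z_l$. For $l\ge1$ we use $\norm{Z_l}_{H^{-1}}\lesssim\norm Z_{X^{l-1/2}}$ and
\[
t^{1/2}\norm Z_{X^{l-1/2}}\lesssim t^{-3/2}\norm{Z_l}_X+t^{5/2}\norm Z_{X^{l-1}} .
\]
The function $e_l=E_t(Z_l)^{1/2}$ then satisfies
\[
|e_l'|\le\Big(\frac\lambda t+\frac{C_l}{t^{5/4}}\Big)e_l+C_lt^{1/2}\norm f_{X^l}+C_lt^{5/2}\sum_{i=0}^{l-1}\big(1+\norm h_{i+d}\big)\norm Z_{X^{l-1-i}} .
\]
Set $[Z]_{j,l}=\sup_tt^{\lambda+1+4j}\norm{Z(t)}_{X^l}$. The function $t^{-5/4}$ is integrable, and $t^\lambda e_l\to0$. Gr\"onwall's inequality from $t=+\infty$ gives
\[
[Z]_{j,l}\lesssim\norm f_{j+l+d}+\sum_{i=0}^{l-1}\big(1+\norm h_{i+d}\big)[Z]_{j+1,\,l-1-i}.
\]
By induction on $l$ and \eqref{tamecoef}, we get $[Z]_{j,l}\lesssim\mathfrak M_{j+l}$ for all $j,l$.

\medskip\noindent\textbf{Step 2. Derivatives in time and conclusion}

The equation gives
\[
\partial^\alpha\partial_tZ=\partial^\alpha f-\sum_{\gamma\le\alpha}\binom\alpha\gamma\partial_x\big(M^{(\gamma)}\partial^{\alpha-\gamma}Z\big).
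\]
By induction on the number of time derivatives, \eqref{tamecoef} and Step 1 yield
\[
\sup_tt^{4j}\norm{\partial^\alpha Z}_X\lesssim\mathfrak M_{j+|\alpha|}.
\]
Since $X^1\subset L^2\times L^2$, this is the stated estimate. It implies uniqueness.

For existence, note that \eqref{eqz} is a symmetric hyperbolic pseudodifferential system, perturbed by an operator $\mathcal R$ that is bounded on every $H^l$. Its Cauchy problem is well posed in $H^\infty$ on bounded time intervals \cite[Section 23.1]{Ho85}. Hence, for each $T$, the equation $\cL Z^{(T)}=\chi_0(t/T)f$ has a smooth solution that vanishes for $t\ge2T$. This solution belongs to $\cE$. As $T\to\infty$, the right side tends to $f$ in $\cE$. By the estimate just proved, $Z^{(T)}$ converges in $\cE$, and its limit solves $\cL Z=f$.
\end{proof}

\end{document}
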